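\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\keywords}[1]{{{\bf Keywords: }#1}}
\newcommand{\AMSclass}[1]{{{\bf A.M.S. subject classification: }#1}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{varnote}{Note}
\newenvironment{note}{\begin{varnote}\em}{\em\end{varnote}}
\newenvironment{proof}[1][Proof]{\par\noindent{\bf #1.} }{\hfill$\square$\par\medskip}

\begin{document}

\title{Kaplansky's conjectures and Cauchy's theorem for Hopf algebras in
characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  We prove that a Hopf algebra of prime dimension over any field is
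  commutative and cocommutative. This completes the proof of Kaplansky's
  eighth conjecture. Then, we extend the theorems of Lagrange and Cauchy to
  every finite dimensional Hopf algebra $H$ in characteristic $p$: a prime
  $r \neq p$ divides $\dim H$ if and only if it divides the exponent of $H$ or
  the order of the square of the antipode. Finally, we show that a semisimple
  Hopf algebra is cosemisimple and involutory as soon as $p > \dim H$, and
  that it is commutative if $p$ is odd and its dimension is a power of $p$.

  \keywords{finite dimensional Hopf algebra in positive characteristic,
  antipode, exponent, Kaplansky's conjectures.}

  \AMSclass{16T05, 16T20}
\end{abstract}

\section{Introduction}

This article belongs to the study of finite dimensional Hopf algebras in
characteristic $p$. Quantization supplies many such algebras. By reducing
modulo $p$ a quantization of the Witt algebra, Grunspan \cite{G} obtained
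noncommutative and noncocommutative examples of dimension $p^p$, which contain
the Radford algebra. The general theory has not kept pace with the examples.
In characteristic $0$, it rests on the trace of the square $S^2$ of the
antipode. In characteristic $p$, this trace is only known modulo $p$, and basic
questions have remained open.

We consider three of them. The first is Kaplansky's eighth conjecture
\cite{K}: a Hopf algebra of prime dimension $d$ is commutative and
cocommutative. It was proved by Zhu \cite{Z} in characteristic $0$, by Etingof
and Gelaki \cite{EG1} for $p > d$, and by Ng and Wang \cite{NW} for $p = 2$
and for $d < 4 p$. The range $2 < p < d / 4$ was left open in \cite{NW}. We
prove the conjecture in every characteristic.

The second is whether the exponent and the dimension have the same prime
factors, as they do for a finite group. For semisimple Hopf algebras in
characteristic $0$, one implication is due to Etingof and Gelaki \cite{EG2}
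and the other to Kashina, Sommerh\"auser and Zhu \cite{KSZ}. Taking the order
of $S^2$ into account, we prove both implications for all primes other than
$p$, with no assumption of semisimplicity.

The third is the theorem of Larson and Radford \cite{LR1,LR2}: in
characteristic $0$, a semisimple Hopf algebra is cosemisimple and satisfies
$S^2 = \Id$. The last property is Kaplansky's fifth conjecture. In dimension
$d$, the theorem was extended to very large $p$ by Sommerh\"auser \cite{So},
and to $p > d^{\varphi (d) / 2}$ (for $d>2$, with $\varphi$ the Euler function)
by Etingof and Gelaki \cite{EG1}. We prove it for $p > d$. This threshold
cannot be lowered, because the algebra of functions on
$\mathbb{Z}/ p\mathbb{Z}$ is not cosemisimple. We also prove it for all $p$
not dividing $d$ when the dual Hopf algebra is unimodular. We do not settle the
fifth conjecture for all $p \leqslant d$.

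The method is arithmetic. A suitable tensor power of $S^2$ has an $n$-th root,
defined over a field which does not depend on $n$. Galois theory then forces
congruences modulo large powers of a prime on the multiplicities of its
eigenvalues, and these become equalities in the limit. In Section $2$, this
gives Lagrange's theorem and the eighth conjecture. In Section $3$, we lift the
traces of these roots to characteristic $0$ and obtain Cauchy's theorem.
Section $4$ deals with semisimple Hopf algebras.

\subsection{Definition of the exponent and known results}

Unless otherwise stated, $k$ is an algebraically closed field of characteristic
$p > 0$, and $H$ is a Hopf algebra over $k$ of finite dimension $d$. We set
$\sigma := S^2$.

\begin{definition}
  Let $[n]$ be the $n$-th power of $\Id$ in the convolution algebra
  $\End (H)$, so that $[n] (x) = x_{(1)} \cdots x_{(n)}$ and
  $[0] (x) = \varepsilon (x) 1$. The exponent $\exp H$ is the least
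  $n \geqslant 1$ such that $[n] = [0]$.
\end{definition}

This is the definition of Kashina \cite{Ka}. It agrees with that of
\cite{EG2} when $\sigma = \Id$. Its finiteness will be part of Theorem
\ref{lagrange}. We shall use the following results.

\begin{proposition}
  \label{known}
  \begin{enumerate}
    \item The dimension of a Hopf subalgebra of $H$ divides $d$. If $H$ is
    semisimple, so are its Hopf subalgebras {\em \cite{NZ}}.

    \item The antipode has finite order. If $1$ is the only group-like element
    of $H$, then $H^{\ast}$ is unimodular. If $H$ and $H^{\ast}$ are
    unimodular, then $\sigma^2 = \Id$ and every integral $\Lambda \in H$
    satisfies $\Lambda_{(2)} \otimes \sigma (\Lambda_{(1)}) = \Lambda_{(1)}
    \otimes \Lambda_{(2)}$ {\em \cite{R1,R2}}.

    \item If $H$ is semisimple, then it is unimodular and $\sigma$ is an inner
    automorphism {\em \cite{OS,R2}}.

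    \item We have $\Tr \sigma \neq 0$ if and only if $H$ and $H^{\ast}$ are
    semisimple {\em \cite{LR1}}. In that case $\sigma = \Id$, and if $d$ is
    prime, $H$ is commutative and cocommutative {\em \cite{EG1}}.

    \item If $d = p$, then $H$ is commutative and cocommutative
    {\em \cite{NW}}.

    \item If $H$ is semisimple and the algebra $H^{\ast}$ is local, then $H$
    is commutative {\em \cite{M}}.
  \end{enumerate}
\end{proposition}

\subsection*{Notations.}

We also write $\sigma$ for $\sigma^{\otimes m}$ acting on $H^{\otimes m}$. In
$\Tr \sigma$ and similar expressions, $\sigma$ acts on $H$. Tensor products of
modules carry the diagonal action. Eigenvalues are counted with their algebraic
multiplicities. For a prime $r$, an element of $k^{\times}$ is
{\em $r$-regular} if it is a root of unity of order prime to $r$, and
{\em $r$-singular} otherwise.

Let $\mathcal{O}$ be the ring of Witt vectors of $k$, and
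$\hat{\lambda} \in \mathcal{O}$ the Teichm\"uller lift of $\lambda \in k$. The
{\em Brauer trace} of an operator $A$ of finite order over $k$, with
eigenvalues $\lambda_i$, is
\[ \Br (A) := \sum_i \hat{\lambda}_i . \]
It is a cyclotomic integer, it reduces to $\Tr A$ modulo $p$, and it is
multiplicative on tensor products.

\section{Lagrange's theorem and Hopf algebras of prime dimension}

The arithmetic input is the following lemma.

\begin{lemma}
  \label{galois}Let $K \subset k$ be a finitely generated field, $r \neq p$ a
  prime, and $\lambda \in k^{\times}$ an $r$-singular element. For each
  $n = r^j$, let $A_n$ be a square matrix over $K$, of any size. Then the
  multiplicity of $\lambda$ as an eigenvalue of $A_n^n$ tends $r$-adically to
  $0$ as $j \rightarrow \infty$.
\end{lemma}

\begin{proof}
  Enlarge $K$ so that it contains $\lambda$ and the $r$-th roots of unity. The
  multiplicity is the sum of the degrees of those irreducible factors over $K$
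  of the characteristic polynomial of $A_n$ which divide $X^n - \lambda$. If
  $x^n = \lambda$, then $K (x) / K$ is a tower of Kummer extensions of degree
  $1$ or $r$, so its degree is a power $r^m$. It suffices to show that $m$
  tends to infinity with $j$, uniformly in $x$.

  Suppose that $\lambda$ is a root of unity. Its order is divisible by $r$, so
  the order of $x$ is divisible by $r^{j + 1}$. The algebraic closure
  $\mathbb{F}$ of $\mathbb{F}_p$ in $K$ is finite, and
  $r^m = [\mathbb{F} (x) : \mathbb{F}]$. Hence
  $|\mathbb{F}|^{r^m} > r^{j + 1}$.

  Otherwise $\lambda$ is transcendental over $\mathbb{F}_p$, and there is a
  valuation $v : K^{\times} \rightarrow \mathbb{Z}$ with $v (\lambda) \neq 0$.
  Taking the norm of $x^n = \lambda$ shows that $r^j$ divides
  $r^m v (\lambda)$.
\end{proof}

We shall always take for $K$ the field generated by the structure constants of
$H$ in some basis. We now construct two families of $n$-th roots over this
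field. For $n \geqslant 2$, define an operator $\tau_n$ on
$H^{\otimes (n - 1)}$ by
\begin{equation}
  \tau_n (x_1 \otimes \cdots \otimes x_{n - 1}) := S (x_1) \cdot (x_2 \otimes
  \cdots \otimes x_{n - 1} \otimes 1) . \label{tau}
\end{equation}
Thus $\tau_2 = S$. This is the cyclic operator of Connes and Moscovici, to whom
the first assertion of the next lemma is due \cite{CM}.

\begin{lemma}
  \label{cyclic}We have $\tau_n^n = \sigma$. Moreover, for $s \geqslant 2$ and
  $m \geqslant 1$, the operator $\tau_{sm}^m$ is conjugate to
  $\tau_s \otimes \gamma$, where $U := H^{\otimes (m - 1)}$ and $\gamma$ acts
  on $U^{\otimes s}$ by
  \[ \gamma (u_1 \otimes \cdots \otimes u_s) := u_2 \otimes \cdots \otimes u_s
     \otimes \sigma (u_1) . \]
\end{lemma}

\begin{proof}
  For left modules $V$ and $V'$, the space of coinvariants
  $k \otimes_H (V \otimes V')$ is the quotient of $V \otimes V'$ by the
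  relations $hv \otimes v' = v \otimes S (h) v'$. If $\phi : V \rightarrow V$
  satisfies $\phi (hv) = \sigma (h) \phi (v)$, the map
  $v \otimes v' \mapsto v' \otimes \phi (v)$ sends the relation attached to $h$
  to a relation attached to $S (h)$. Hence
  \begin{equation}
    c (x_0 \otimes \cdots \otimes x_{n - 1}) := x_1 \otimes \cdots \otimes
    x_{n - 1} \otimes \sigma (x_0) \label{c}
  \end{equation}
  induces an operator on $k \otimes_H H^{\otimes n}$, and $c^n = \sigma$.

  The map $h \otimes u \mapsto h_{(1)} \otimes h_{(2)} u$ commutes with
  $\sigma$ and identifies the free module on the vector space
  $H^{\otimes (n - 1)}$ with $H^{\otimes n}$. So $u \mapsto 1 \otimes u$
  identifies $H^{\otimes (n - 1)}$ with $k \otimes_H H^{\otimes n}$. Under this
  identification, $c$ becomes $\tau_n$. This proves the first assertion.

  For $n = sm$, write $H^{\otimes n} = V^{\otimes s}$ with
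  $V = H^{\otimes m}$. Then $c^m$ moves the first factor $V$ to the end and
  applies $\sigma$ to it. As above, $V$ is the free module on $U$, compatibly
  with $\sigma$. Hence $k \otimes_H V^{\otimes s} = (k \otimes_H H^{\otimes s})
  \otimes U^{\otimes s}$, and $c^m$ becomes $\tau_s \otimes \gamma$.
\end{proof}

Next, for a left comodule $Y$ and a right module $F$, define an operator on
$Y \otimes F$ by $W_{Y, F} (y \otimes f) := y_{(0)} \otimes fy_{(- 1)}$. It is
invertible, and
\begin{equation}
  W_{Y, F}^n (y \otimes f) = y_{(0)} \otimes f \cdot [n] (y_{(- 1)}) .
  \label{wn}
\end{equation}
So the order of $W_{Y, F}$ divides $\exp H$, with equality for $Y = F = H$.

\begin{theorem}
  \label{lagrange}The exponent of $H$ is finite. If a prime $r \neq p$ divides
  $\exp H$ or the order of $\sigma$, then it divides $d$.
\end{theorem}

\begin{proof}
  Let $r$ be a prime not dividing $pd$. We let $n$ run through the powers of
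  $r$, and all limits are $r$-adic.

  Suppose that $r$ divides the order of $\sigma$. The eigenvalues
  $\lambda_1, \ldots, \lambda_d$ of $\sigma$ generate a finite cyclic group
  $\Gamma$ of order divisible by $r$. Choose a character
  $\chi : \Gamma \rightarrow \mathbb{C}^{\times}$ of order $r$, and set
  $t := \sum \chi (\lambda_i) \in \mathbb{Z} [e^{2 \pi \mathrm{i} / r}]$. Then
  $t \neq d$. The sum of $\chi (\lambda) - 1$ over the eigenvalues of
  $\tau_n^n = \sigma^{\otimes (n - 1)}$ is $t^{n - 1} - d^{n - 1}$. Only the
  $r$-singular elements of $\Gamma$ contribute to it, so it tends to $0$ by
  Lemma \ref{galois}. Since $t^r \equiv d \equiv d^r$ modulo $r$, we also have
  $t^n - d^n \rightarrow 0$. Therefore,
  \[ d^{n - 1} (d - t) = t (t^{n - 1} - d^{n - 1}) - (t^n - d^n)
     \longrightarrow 0. \]
  As $r$ does not divide $d$, we get $t = d$, a contradiction.

  For the exponent, consider the operator on $H \otimes H^{\otimes n}$ given by
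  \[ y \otimes f_1 \otimes \cdots \otimes f_n \longmapsto y_{(2)} \otimes f_2
     \otimes \cdots \otimes f_n \otimes f_1 y_{(1)} . \]
  Its $n$-th power is $W_{H, H^{\otimes n}}$. The right module $H^{\otimes n}$
  is free, so this power is a direct sum of $d^{n - 1}$ copies of $W_{H, H}$.
  If an $r$-singular element has multiplicity $m$ as an eigenvalue of
  $W_{H, H}$, Lemma \ref{galois} gives $md^{n - 1} \rightarrow 0$, so $m = 0$.
  Thus the semisimple part of $W_{H, H}$ has finite order prime to $r$. The
  order of its unipotent part is a power of $p$.
\end{proof}

Radford's formula for $S^4$ already controls the odd prime factors of the order
of $\sigma$. The prime $2$ is the one needed for the eighth conjecture.

\begin{theorem}
  \label{prime}A Hopf algebra of prime dimension over an arbitrary field is
  commutative and cocommutative.
\end{theorem}

\begin{proof}
  We may take the field algebraically closed and, by \cite{Z}, of
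  characteristic $p > 0$. Algebras of dimension $2$ are commutative, and the
  case $d = p$ is Proposition \ref{known}(5). So let $d$ be an odd prime
  different from $p$.

  If $H$ or $H^{\ast}$ has a group-like element other than $1$, it is the group
  algebra of $\mathbb{Z}/ d\mathbb{Z}$ by Proposition \ref{known}(1).
  Otherwise $\sigma^2 = \Id$ by Proposition \ref{known}(2). If $p = 2$, then
  $\sigma$ is unipotent. If $p \neq 2$, Theorem \ref{lagrange} with $r = 2$
  gives $\sigma = \Id$. In both cases $\Tr \sigma = d \neq 0$, and Proposition
  \ref{known}(4) applies.
\end{proof}

\section{Traces of the cyclic operators and Cauchy's theorem}

For a group algebra, the trace of $\tau_n$ counts the solutions of $x^n = 1$.
For a prime $n$ not dividing the order of the group, there is only one. The
next proposition extends this fact to all Hopf algebras.

\begin{proposition}
  \label{one}Let $s \neq p$ be a prime and $q \geqslant 1$ an integer prime to
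  $s$. Assume that the eigenvalues of $\sigma^q$ are $(s - 1)$-th roots of
  unity, and that $s$ does not divide the norm of the cyclotomic integer
  $t := \Br (\sigma^q)$. Then $\Br (\tau_s^q) = 1$.
\end{proposition}

\begin{proof}
  Let $n$ run through the powers of $s$. Set $\nu := \Br (\tau_s^q)$ and
  $B_n := (\tau_{sn}^q)^n$. By Lemma \ref{cyclic}, $B_n^s = \sigma^q$ on
  $H^{\otimes (sn - 1)}$, and $B_n$ is conjugate to
  $\tau_s^q \otimes \gamma^q$, with $U = H^{\otimes (n - 1)}$.

  We first compute $\Br (\gamma^q)$. Choose a basis $(u_i)$ of $U$ in which
  $\sigma$ is triangular. Filtering $U^{\otimes s}$ by the sum of the indices,
  we may replace $\sigma$ by its diagonal part. Then $\gamma^q$ permutes the
  lines spanned by the tensors $u_{i_1} \otimes \cdots \otimes u_{i_s}$. An
  orbit of $s$ lines contributes $0$ to the Brauer trace. On $u_i^{\otimes s}$,
  the eigenvalue of $\gamma$ is that of $\sigma$ on $u_i$. So
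  $\Br (\gamma^q) = t^{n - 1}$, and
  \[ \Br (B_n^s) - \Br (B_n) = t^{sn - 1} - \nu t^{n - 1} . \]

  The eigenvalues of $B_n$ are $s (s - 1)$-th roots of unity, and the
  $s$-regular ones satisfy $\lambda^s = \lambda$. By Lemma \ref{galois}, the
  left hand side therefore tends $s$-adically to $0$, in a fixed ring of
  cyclotomic integers. In this ring $t^s \equiv t$ modulo $s$, so
  $t^{sn} - t^n \rightarrow 0$. It follows that $t^n (1 - \nu) \rightarrow 0$.
  Since $t$ is invertible modulo $s$, we get $\nu = 1$.
\end{proof}

To pass from the primes $s$ to other values of $n$, we need to know how the
traces vary with $n$. The numbers $\Tr \tau_n \in k$ are the indicators of
Kashina, Montgomery and Ng, and they satisfy a linear recurrence
\cite{KMN,Sh}. We need a substitute for this recurrence in $\mathcal{O}$,
although $H$ need not lift to $\mathcal{O}$. It is provided by the following
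classical congruence, which holds for any lift of a matrix.

\begin{lemma}
  \label{lift}Let $A$ be a square matrix over $\mathcal{O}$ whose reduction
  $\bar{A}$ has finite order. Then
  $\Tr (A^{p^j}) \equiv \Br (\bar{A}^{p^j})$ modulo $p^{j + 1}$.
\end{lemma}

\begin{proof}
  After a conjugation, $A = A_0 + pB$, where $A_0$ is triangular with
  Teichm\"uller lifts on the diagonal. Expand $A^{p^j}$ into words in $A_0$ and
  $pB$, and group them into orbits under cyclic rotation. The trace is constant
  on each orbit. If a word contains $pB$ and its orbit has $p^{j - i}$
  elements, then it contains $pB$ at least $p^i$ times. Since
  $p^i + j - i \geqslant j + 1$, only $A_0^{p^j}$ contributes modulo
  $p^{j + 1}$.
\end{proof}

Set $G (x \otimes y) := x_{(1)} y \otimes x_{(2)}$. With subscripts indicating
tensor factors, (\ref{tau}) reads
\[ \tau_n = G_{n - 2, n - 1} \cdots G_{23} G_{12} S_1 . \]
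Fix a basis $(e_x)$ of $H$ and lift the matrices of $G$ and $S$ arbitrarily to
matrices $\tilde{G}$ and $\tilde{S}$ over $\mathcal{O}$. The same formula then
defines a lift $\tilde{\tau}_n$ of $\tau_n$ for every $n$.

\begin{proposition}
  \label{transfer}For each $q \geqslant 1$, there are a square matrix $T$, a
  column vector $\alpha$ and a row vector $\beta$ over $\mathcal{O}$ such that
  \begin{equation}
    \Tr (\tilde{\tau}_n^q) = \beta T^{n - 2} \alpha \qquad \text{for all } n
    \geqslant 2, \label{tr}
  \end{equation}
  and $T^{q \exp H} \equiv \Id$ modulo $p$. For $q = 1$, the reduction of $T$
  is $W_{H, H^{\ast}}$, where $H$ acts on $H^{\ast}$ by
  $(f \cdot h) (z) = f (hz)$.
\end{proposition}

\begin{proof}
  Write $\tilde{S} e_y = \sum \tilde{S}^x_y e_x$ and
  $\tilde{G} (e_x \otimes e_y) = \sum \tilde{G}^{y', x'}_{x, y} e_{y'} \otimes
  e_{x'}$. Then
  \[ \Tr (\tilde{\tau}_n^q) = \sum \prod_{a \in \mathbb{Z}/ q\mathbb{Z}}
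     \Big( \tilde{S}^{x_{a, 1}}_{y_{a, 1}} \;
     \delta_{x_{a, n - 1},\, y_{a + 1, n - 1}} \prod_{i = 1}^{n - 2}
     \tilde{G}^{y_{a + 1, i},\, x_{a, i + 1}}_{x_{a, i},\, y_{a, i + 1}}
     \Big), \]
  where the sum is over all indices $x_{a, i}$ and $y_{a, i}$ with
  $1 \leqslant i \leqslant n - 1$. Here $(y_{a, i})_i$ is the input of the
  $a$-th copy of $\tilde{\tau}_n$. Grouping the factors according to $i$
  gives (\ref{tr}). The rows and columns of $T$ are indexed by pairs of
  $q$-tuples, and its entry in row $(x', y')$ and column $(x, y)$ is
  $\prod_a \tilde{G}^{y_{a + 1}, x'_a}_{x_a, y'_a}$.

  View the reduction $\bar{T}$ as an operator on
  $H^{\otimes q} \otimes (H^{\ast})^{\otimes q}$. Let $W_{a, b}$ be
  $W_{H, H^{\ast}}$ acting on the $a$-th factor $H$ and the $b$-th factor
  $H^{\ast}$. Let $P$ send $f_1 \otimes \cdots \otimes f_q \in
  (H^{\ast})^{\otimes q}$ to $f_2 \otimes \cdots \otimes f_q \otimes f_1$. Set
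  $L_j := \prod_a W_{a, a + j}$, with indices modulo $q$. The formula for $G$
  gives $\bar{T} = L_0 P$. Since $L_j P = PL_{j + 1}$, we have
  $\bar{T}^q = L_q \cdots L_2 L_1$.

  Now take $a, b$ in $\{1, \ldots, q\}$, and set
  $D_j := \prod_{b - a = j} W_{a, b}$ for $|j| < q$. Then $L_q = D_0$, and
  $L_j = D_{j - q} D_j$ for $0 < j < q$. If $0 < i \leqslant j < q$, the
  operators $D_j$ and $D_{i - q}$ act on different factors and commute. Hence
  \[ \bar{T}^q = (D_0 D_{- 1} \cdots D_{1 - q}) (D_{q - 1} \cdots D_2 D_1) . \]
  This is conjugate to $D_{q - 1} \cdots D_1 D_0 D_{- 1} \cdots D_{1 - q}$. In
  the latter product, the $W_{a, b}$ are applied by increasing $b$ for fixed
  $a$, and by decreasing $a$ for fixed $b$. So it equals $W_{Y, F}$, where
  $F = (H^{\ast})^{\otimes q}$ and $Y = H^{\otimes q}$ has the coaction
  \[ y_1 \otimes \cdots \otimes y_q \longmapsto y_{q (1)} \cdots y_{1 (1)}
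     \otimes (y_{1 (2)} \otimes \cdots \otimes y_{q (2)}) . \]
  By (\ref{wn}), the order of $\bar{T}^q$ divides $\exp H$.
\end{proof}

We can now prove the converse of Theorem \ref{lagrange}. The congruence modulo
$r$ which ends the proof is the one used in \cite{KSZ}.

\begin{theorem}
  \label{cauchy}A prime $r \neq p$ divides $d$ if and only if it divides
  $\exp H$ or the order of $\sigma$.
\end{theorem}

\begin{proof}
  Let $N$ be the product of $\exp H$ and the order of $\sigma$, and suppose
  that $r$ does not divide $pN$. By Theorem \ref{lagrange}, it remains to show
  that $r$ does not divide $d$.

  Let $j$ be a positive multiple of $r - 1$, and set $q := Np^j$. The order of
  $\tau_r^N$ divides $r$, so $\tau_r^q = \tau_r^N$. The matrix $T$ of
  Proposition \ref{transfer} satisfies $T^{qN} \equiv \Id$ modulo $p$, hence
  $T^{q^2} \equiv \Id$ modulo $p^{j + 1}$. By Dirichlet's theorem, there is a
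  prime $s > \max (d, q)$ with $s \equiv r$ modulo $q^2$. Lemma \ref{lift} and
  (\ref{tr}) give
  \[ \Br (\tau_r^N) \equiv \Tr (\tilde{\tau}_r^q) \equiv
     \Tr (\tilde{\tau}_s^q) \equiv \Br (\tau_s^q) \pmod{p^{j + 1}} . \]
  As $\sigma^q = \Id$, Proposition \ref{one} applies with $t = d$, and the
  right hand side is $1$. Since $j$ is arbitrarily large,
  $\Br (\tau_r^N) = 1$.

  But $\Br (\tau_r^N)$ is a sum of $d^{r - 1}$ roots of unity of order dividing
  $r$. Reducing modulo $1 - \zeta$, for a primitive $r$-th root of unity
  $\zeta$, we obtain $d^{r - 1} \equiv 1$ modulo $r$.
\end{proof}

In particular, $d$ is a power of $p$ if and only if $\exp H$ and the order of
$\sigma$ are powers of $p$. This characterizes the class of Hopf algebras to
which the quantizations of \cite{G} belong.

\begin{note}
  The prime $p$ must be excluded. For $p$ odd, Sweedler's algebra of dimension
  $4$ has generators $g, x$ with $g^2 = 1$ and
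  $\Delta (x) = x \otimes 1 + g \otimes x$. Then $[2 j] (x) = j (1 + g) x$, so
  $p$ divides the exponent.
\end{note}

\section{Semisimple Hopf algebras}

When $H$ is semisimple, the recurrence satisfied by $\Tr \tau_n$ is short. The
reason is the following lemma.

\begin{lemma}
  \label{short}Let $X$ be a simple $H$-module. The images of the maps $[n]$,
  $n \geqslant 0$, in the convolution algebra $\Hom (H, \End X)$ span a
  subalgebra of dimension at most $d$.
\end{lemma}

\begin{proof}
  Expanding the coproducts and using
  $h_{(2)} S^{- 1} (h_{(1)}) = \varepsilon (h) 1$ repeatedly, we find
  \[ h_{(2)} \, [n] \big( S^{- 1} (h_{(1)}) x h_{(3)} \big) = [n] (x) \, h . \]
  Let $H$ act on $I := \Hom (H, X)$ by
  $(h \psi) (x) := h_{(2)} \psi (S^{- 1} (h_{(1)}) x h_{(3)})$. The identity
  says that $v \mapsto (x \mapsto [n] (x) v)$ belongs to $\Hom_H (X, I)$. As
  $X$ is simple, this space has dimension at most $\dim I / \dim X = d$.
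\end{proof}

\begin{theorem}
  \label{fifth}Let $H$ be semisimple, and assume one of the following
  conditions:
  \begin{enumerate}
    \item[(a)] $p > d$;

    \item[(b)] $p$ does not divide $d$, and $H^{\ast}$ is unimodular.
  \end{enumerate}
  Then $H$ is cosemisimple and $S^2 = \Id$.
\end{theorem}

By Proposition \ref{known}(4), it suffices to show that $\Tr \sigma \neq 0$.

\medskip

\begin{proof}[Proof under (a)]
  First, $t := \Br (\sigma)$ is not zero. Indeed, on each block $\End X$ of
  $H$, the automorphism $\sigma$ is the conjugation by some $u$. After
  rescaling, the eigenvalues $\lambda_i$ of $u$ are roots of unity. Under any
  complex embedding, the block contributes
  $| \sum \hat{\lambda}_i |^2 \geqslant 0$ to $t$, and the block of the trivial
  module contributes $1$.

  Let $N$ be the largest divisor prime to $p$ of the product of $\exp H$ and
  the order of $\sigma$. Then $z := [N] - [0]$ is nilpotent for convolution.
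  Since $H$ is the product of the algebras $\End X$, Lemma \ref{short} gives
  $z^d = 0$. Hence, in the convolution algebra,
  \[ [1 + Nj] = \sum_{i = 0}^{d - 1} \binom{j}{i} \, [1] \, z^i . \]
  By (\ref{wn}) and Proposition \ref{transfer} with $q = 1$, there is a linear
  form on $\End (H)$ which sends $[n]$ to $\Tr \tau_n$ for all
  $n \geqslant 2$. As $d < p$ and $p$ does not divide $N$, we get a polynomial
  $Q$ over $k$, of degree at most $d - 1 \leqslant p - 2$, such that
  \[ \Tr \tau_n = Q (n) \qquad \text{for all } n \geqslant 2 \text{ with } n
     \equiv 1 \pmod{N} . \]

  Each nonzero class modulo $p$ contains a prime $s \equiv 1$ modulo $N$ which
  does not divide the norm of $t$. Proposition \ref{one} with $q = 1$ gives
  $Q (s) = 1$. So $Q - 1$ has $p - 1$ roots, and $Q = 1$. Finally, choose a
  power $n > 1$ of $p$ with $n \equiv 1$ modulo $N$. Then
  $(\Tr \sigma)^{n - 1} = \Tr (\tau_n^n) = (\Tr \tau_n)^n = 1$.
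\end{proof}

Under (b), Jordan blocks take the place of the Galois orbits of Lemma
\ref{galois}.

\medskip

\begin{proof}[Proof under (b)]
  We have $\sigma^2 = \Id$. If $p = 2$, then $\Tr \sigma = d \neq 0$. So let
  $p$ be odd, and let $n > 1$ be a power of $p$.

  The operator $c$ of (\ref{c}) satisfies $c^{2 n} = \Id$. It permutes the
  lines spanned by the tensor products of the vectors of an eigenbasis of
  $\sigma$. Each orbit of lines gives one Jordan block of the unipotent
  operator $c^2$. So the sizes of these blocks divide $n$.

  Let $\Lambda \in H$ be the integral with $\varepsilon (\Lambda) = 1$. By
  Proposition \ref{known}(2), the algebra automorphism $c$ of $H^{\otimes n}$
  fixes $\Lambda_{(1)} \otimes \cdots \otimes \Lambda_{(n)}$. So the action of
  $\Lambda$ on $H^{\otimes n}$ is a projector commuting with $c$. Its image
  maps isomorphically onto the coinvariants. Therefore $\tau_n^2$ is a direct
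  summand of $c^2$, and the sizes of its Jordan blocks also divide $n$.

  On taking the $(n / p)$-th power, a block of size $n$ splits into blocks of
  size $p$, and a smaller one splits into blocks of size $1$. So the number
  $f_n$ of blocks of size $1$ of $\tau_n^{2 n / p}$ satisfies
  \[ f_n \equiv d^{n - 1} \pmod{n} . \]
  By Lemma \ref{cyclic}, $\tau_n^{2 n / p}$ is conjugate to
  $\tau_p^2 \otimes \gamma^2$, with $\dim U = d^{n / p - 1}$. The operator
  $\gamma^2$ has $\dim U$ blocks of size $1$, and its other blocks have size
  $p$. A block of size $p$ is a free $k [\mathbb{Z}/ p\mathbb{Z}]$-module, and
  so is its tensor product with any module. Hence $f_n = f_p d^{n / p - 1}$.
  Since $d^n \equiv d^{n / p}$ modulo $n$ and $p$ does not divide $d$, we get
  $f_p \equiv 1$ modulo $n$ for every $n$. Thus $f_p = 1$.

  The two eigenspaces of $\sigma$ in $H^{\otimes (p - 1)}$ are stable under
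  $\tau_p^2$, which has one block of size $1$ and all others of size $p$. So
  their dimensions are $0$ and $1$ modulo $p$, in some order. This gives
  $(\Tr \sigma)^{p - 1} \neq 0$.
\end{proof}

We finish with the opposite case, where $d$ is a power of $p$. The proof uses
Brauer's $p$-th power map modulo commutators, as in the modular theory of
finite groups.

\begin{theorem}
  \label{ppower}Let $p$ be odd. A semisimple Hopf algebra over $k$ whose
  dimension is a power of $p$ is commutative. In other words, it is the algebra
  of functions on a finite $p$-group.
\end{theorem}

\begin{proof}
  By Proposition \ref{known}(1), the group-like elements of $H$ form a
  $p$-group with a semisimple group algebra. This group is trivial, so
  $H^{\ast}$ is unimodular and $\sigma^2 = \Id$. Theorem \ref{lagrange} gives
  $\sigma = \Id$. By Proposition \ref{known}(2), the integral $\Lambda$ with
  $\varepsilon (\Lambda) = 1$, viewed as a linear form on $A := H^{\ast}$,
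  vanishes on $[A, A]$.

  The map $f \mapsto f^d$ induces an additive map on $A / [A, A]$. So
  $w (f) := \Lambda (f^d)^{1 / d}$ is a linear form on $A$, with $w (1) = 1$.
  It vanishes on $[A, A]$ and on the radical of $A$, so it is a linear
  combination of characters. Thus $w$ lies in $R \otimes k \subset H$, where
  $R$ is the Grothendieck ring of finite dimensional $A$-modules.

  Let $\chi$ be the character of an $A$-module. For $z \in A \otimes A$, we
  have
  \[ (\chi \otimes \Lambda) (z^d) = \big( (\chi \otimes w) (z) \big)^d, \]
  because both sides are additive and agree on pure tensors. Taking
  $z = \Delta (f)$ and using $\chi \Lambda = \chi (1) \Lambda$, we obtain
  $\chi w = \chi (1) w$. So $w$ is an idempotent of $R \otimes k$ which
  generates a left ideal of dimension $1$.

  Lift $w$ to an idempotent $\tilde{w} \in R \otimes \mathcal{O}$. The left
  ideal it generates is a direct summand of rank $1$, hence equals
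  $\mathcal{O} \tilde{w}$. The ring homomorphism
  $\dim : R \otimes \mathcal{O} \rightarrow \mathcal{O}$ sends $\tilde{w}$ to
  an idempotent congruent to $1$, that is, to $1$. It follows that
  $y \tilde{w} = \dim (y) \tilde{w}$ for all $y$. On the other hand, the class
  $\rho$ of the regular module satisfies $\rho y = \dim (y) \rho$. Hence
  \[ \rho = \rho \tilde{w} = d \tilde{w} . \]
  As $d$ is a power of $p$, it divides the multiplicity of the trivial module
  in a composition series of $A$. So all composition factors of $A$ are
  trivial, $A$ is local, and Proposition \ref{known}(6) applies.
\end{proof}

\begin{note}
  For $p$ odd, a noncommutative and noncocommutative Hopf algebra of dimension
  $p^n$ is therefore neither semisimple nor cosemisimple. In particular, no
  Hopf algebra deformation of a nonabelian restricted enveloping algebra, such
  as that of the Witt algebra, has a semisimple generic fibre.
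\end{note}

\begin{thebibliography}{KMN}
  \bibitem[CM]{CM} A. Connes and H. Moscovici, Cyclic cohomology and Hopf
  algebras, {\em Lett. Math. Phys.} 48 (1999), 97--108.

  \bibitem[EG1]{EG1} P. Etingof and S. Gelaki, On finite-dimensional semisimple
  and cosemisimple Hopf algebras in positive characteristic, {\em Internat.
  Math. Res. Notices} (1998), 851--864.

  \bibitem[EG2]{EG2} P. Etingof and S. Gelaki, On the exponent of
  finite-dimensional Hopf algebras, {\em Math. Res. Lett.} 6 (1999), 131--140.

  \bibitem[G]{G} C. Grunspan, Quantizations of the Witt algebra and of simple
  Lie algebras in characteristic $p$, arXiv:math/0311197.

  \bibitem[K]{K} I. Kaplansky, {\em Bialgebras}, Lecture notes, University of
  Chicago, 1975.

  \bibitem[Ka]{Ka} Y. Kashina, On the order of the antipode of Hopf algebras in
  ${}^H_H \mathcal{YD}$, {\em Comm. Algebra} 27 (1999), 1261--1273.

  \bibitem[KMN]{KMN} Y. Kashina, S. Montgomery and S.-H. Ng, On the trace of
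  the antipode and higher indicators, {\em Israel J. Math.} 188 (2012), 57--89.

  \bibitem[KSZ]{KSZ} Y. Kashina, Y. Sommerh\"auser and Y. Zhu, On higher
  Frobenius--Schur indicators, {\em Mem. Amer. Math. Soc.} 181 (2006), no. 855.

  \bibitem[LR1]{LR1} R. Larson and D. Radford, Finite dimensional cosemisimple
  Hopf algebras in characteristic $0$ are semisimple, {\em J. Algebra} 117
  (1988), 267--289.

  \bibitem[LR2]{LR2} R. Larson and D. Radford, Semisimple cosemisimple Hopf
  algebras, {\em Amer. J. Math.} 110 (1988), 187--195.

  \bibitem[M]{M} A. Masuoka, Semisimplicity criteria for irreducible Hopf
  algebras in positive characteristic, {\em Proc. Amer. Math. Soc.} 137 (2009),
  1925--1932.

  \bibitem[NW]{NW} S.-H. Ng and X. Wang, Hopf algebras of prime dimension in
  positive characteristic, {\em Bull. Lond. Math. Soc.} 51 (2019), 459--465;
  arXiv:1810.00476.

  \bibitem[NZ]{NZ} W. Nichols and M. Zoeller, A Hopf algebra freeness theorem,
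  {\em Amer. J. Math.} 111 (1989), 381--385.

  \bibitem[OS]{OS} U. Oberst and H.-J. Schneider, \"Uber Untergruppen endlicher
  algebraischer Gruppen, {\em Manuscripta Math.} 8 (1973), 217--241.

  \bibitem[R1]{R1} D. Radford, The order of the antipode of a finite
  dimensional Hopf algebra is finite, {\em Amer. J. Math.} 98 (1976), 333--355.

  \bibitem[R2]{R2} D. Radford, The trace function and Hopf algebras, {\em J.
  Algebra} 163 (1994), 583--622.

  \bibitem[Sh]{Sh} K. Shimizu, On indicators of Hopf algebras, {\em Israel J.
  Math.} 207 (2015), 155--201.

  \bibitem[So]{So} Y. Sommerh\"auser, On Kaplansky's fifth conjecture, {\em J.
  Algebra} 204 (1998), 202--224.

  \bibitem[Z]{Z} Y. Zhu, Hopf algebras of prime dimension, {\em Internat. Math.
  Res. Notices} (1994), 53--59.
\end{thebibliography}

\end{document}
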